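\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Eq}{Eq}
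\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\NC}{NC}

\begin{document}

\title{On the Spectral Gap of Generic Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gamburd, Jakobson and Sarnak conjectured that for almost every $k$-tuple in $\SU(2)$, the averaging operator has a gap in the $n$-dimensional irreducible representation which is bounded below independently of $n$. The known lower bound, due to Varj\'u, has order $(\log n)^{-2}$. For every $k\ge5$ we prove a lower bound of order $(\log\log n)^{-A}$, where $A$ is an absolute constant. The conjecture itself remains open. The proof constructs random words which preserve every almost invariant function unusually well, and whose values are nevertheless equidistributed.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SU(2)$, let $\pi_n$ be its irreducible representation of dimension $n$, and let $g=(g_1,\dots,g_k)\in G^k$. The speed at which the random walk generated by $g$ spreads at scale $1/n$ is governed by
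\[
\gap_n(g)=1-\Big\Vert\frac1{2k}\sum_{i=1}^k\big(\pi_n(g_i)+\pi_n(g_i)^{-1}\big)\Big\Vert .
\]
If $g$ generates a dense subgroup, this number is positive for each $n\ge2$. The tuple has a \emph{spectral gap} if $\inf_{n\ge2}\gap_n(g)>0$.

\begin{conjecture}[Gamburd--Jakobson--Sarnak \cite{GJS}]\label{conj}
For $k\ge2$, Haar-almost every $g\in G^k$ has a spectral gap.
\end{conjecture}

The first tuples with a spectral gap came from automorphic forms (\cite{Dr,LPS}), and an elementary construction was given in \cite{GJS}. Bourgain and Gamburd (\cite{BG}) proved that there is a spectral gap whenever the entries are algebraic and the generated subgroup is dense. Benoist and de Saxc\'e (\cite{BdS}) extended this to all compact simple groups. The tuples obtained in these ways form a null set. It is also known that the set of tuples with a spectral gap is either null or conull, by Fisher (\cite{Fi}) for $k\ge3$ and by Pikhurko and Sakamoto (\cite{PS}) for $k=2$.

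For a generic tuple, the method of Bourgain and Gamburd lacks its Diophantine input. It needs words of length $\ell$ to stay at distance $e^{-O(\ell)}$ from the identity, while Kaloshin and Rodnianski (\cite{KR}) obtain $e^{-O(\ell^2)}$. To our knowledge, the best published estimates of $\gap_n$ for generic tuples are those which hold for all dense subgroups. Dolgopyat (\cite{Do}) proved that $\gap_n(g)$ is at least a negative power of $\log n$, and Varj\'u (\cite{Va}) proved that $\gap_n(g)\gg_g(\log n)^{-2}$. See \cite{SS} for bounds of this type with computable constants.

Our main result replaces $\log n$ by $\log\log n$.

\begin{thm}\label{thm:main}
There is an absolute constant $A$ such that for every $k\ge5$ and Haar-almost every $g\in G^k$,
\[
\gap_n(g)\gg_g(\log\log 4n)^{-A}\qquad\text{for all }n\ge2 .
\]
More precisely, if $g_4,g_5$ generate a dense subgroup, then the estimate holds for almost every $(g_1,g_2,g_3)$ and for every $g_6,\dots,g_k$.
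\end{thm}

The proof gives $A=160000$, and we have not tried to lower this value. We do not prove Conjecture~\ref{conj}, which corresponds to $A=0$, and we do not treat $k=2,3,4$. Both limitations are explained in Section~\ref{sec:app}.

\subsection{The Relations Between the Intermediate Properties}

We do not estimate the simple random walk directly. We work with a larger class of random words, and attach to each of them a \emph{cost}, which measures how badly it can fail to preserve an almost invariant function. We consider three properties of a random word at scale $2^{-t}$. Its value may be non-concentrated ($\NC(t)$) or equidistributed ($\Eq(t)$). Its value may also be almost equidistributed jointly with its derivative with respect to $g$ ($\Jet(t)$). For words whose cost is a small multiple of $t$, and for most $g$, we prove the implications
\[
\Eq\text{ and }\Jet\text{ at coarser scales}\ \Longrightarrow\ \NC\ \Longrightarrow\ \Eq\ \Longrightarrow\ \Jet .
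\]
This is an induction on the scale, and its first arrow is the heart of the paper. Property $\Eq$ then gives the spectral estimate.

\subsection*{Structure of the Article}

Section~\ref{sec:app} contains an application and the remaining problems. In Section~\ref{sec:ideas} we define the cost and the three properties, and reduce Theorem~\ref{thm:main} to Theorems~\ref{thm:gap} and~\ref{thm:exist}. Section~\ref{sec:prelim} collects the tools. Theorem~\ref{thm:gap} is proved in Section~\ref{sec:gap}. The second and third arrows above are proved in Section~\ref{sec:upgrade}. Sections~\ref{sec:double} and~\ref{sec:order} supply the steps of the first arrow, and Section~\ref{sec:induction} assembles them to prove Theorem~\ref{thm:exist}.

\section{An Application and Open Problems}\label{sec:app}

\subsection{The Rate of Equidistribution}

For a dense subgroup, the gap of \cite{Va} shows that the random walk equidistributes with error $\exp(-c\ell^{1/3})$ after $\ell$ steps. For generic tuples we get an almost exponential rate.

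\begin{cor}
Let $k\ge5$. For almost every $g\in G^k$ there is $c>0$ such that the position $S_\ell$ of the simple random walk after $\ell\ge2$ steps satisfies, for every Lipschitz function $\phi$,
\[
\Big|\E\phi(S_\ell)-\int_G\phi\Big|\ll_g\exp\big(-c\ell/(\log\ell)^A\big)\n{\phi}_{\rm Lip}.
\]
\end{cor}

\begin{proof}
Let $\n\phi_{\rm Lip}=1$. Approximate $\phi$ uniformly, within $O(n^{-1/2})$, by a combination of matrix coefficients of $\pi_1,\dots,\pi_n$. On such combinations the supremum norm is at most $n^{3/2}$ times the $L^2$-norm. By Theorem~\ref{thm:main}, the error is $\ll n^{-1/2}+n^{3/2}\exp(-c'\ell(\log\log4n)^{-A})$. Take $\log n$ to be a small multiple of $\ell/(\log\ell)^A$.
\end{proof}

\subsection{What Remains of the Conjecture}

To reach scale $1/n$ we double the entropy of a random word about $\log\log n$ times. Each doubling inserts an auxiliary word, and the relative costs of these words must have a bounded sum. Some of them are therefore smaller than the main word by a power of $\log\log n$. Such a word fails with a correspondingly larger probability, and this is the source of the loss in Theorem~\ref{thm:main}. A doubling step which needs no auxiliary word, or one whose failure probability does not depend on the size of that word, would be a natural route to Conjecture~\ref{conj}.

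The condition $k\ge5$ has a separate origin. We intersect three subvarieties of codimension three, which uses the nine parameters of $g_1,g_2,g_3$. The elements $g_4,g_5$ start the induction. We do not know how to run the argument with fewer parameters.

\section{Main Ideas of the Proof}\label{sec:ideas}

We identify $G$ with the unit quaternions, and its Lie algebra $\g\cong\R^3$ with the imaginary quaternions. Distances are Euclidean, and $\log$ is taken in base $2$.

Fix $g_4,g_5$ generating a dense subgroup. Fix also a closed dyadic cube $\mathcal Y$ inside $\{y\in\g^3:|y_i|<\pi\text{ for all }i\}\subset\R^9$. Let $F$ be the free group on five generators. For $w\in F$ and $y\in\R^9$, let $w(y)\in G$ be the value of $w$ at $(e^{y_1},e^{y_2},e^{y_3},g_4,g_5)$, and let
\[
Dw(y)=dw(y)\,w(y)^{-1}\in\Hom(\R^9,\g)\cong\R^{27}.
\]
The \emph{jet} of $w$ at $y$ is the point $(w(y),Dw(y))$ of the $30$-dimensional space $G\times\R^{27}$.

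Throughout, $J$ is a sufficiently large integer, and
\[
L=2^J,\qquad\eps=J^{-2},\qquad\gamma=J^{-2000},\qquad t_1=J^{10000},\qquad t_0=J^{20000}.
\]
Implied constants may depend on $g_4,g_5$ and $\mathcal Y$, but never on $J$.

A \emph{random word} is a finite probability space $(\Omega,Q)$ with a map $w\colon\Omega\to F$. Points of mass zero are allowed. By the Solovay--Kitaev theorem (see \cite{DN}), every element of $G$ is within $2^{-10t_0}$ of a word in $g_4,g_5$ of length $O(t_0^4)$. Let $a_0,\dots,a_{57}$ be obtained by rounding independent Haar elements to such words. Put
\[
u_0=a_0s_1a_1\cdots s_{57}a_{57},
\]
where $s_1,\dots,s_{57}$ lists each of the first three generators $19$ times. The \emph{base word} $\nu$ is $u_0$ or $u_0^{-1}$, each with probability $1/2$.

\begin{defn}\label{def:cost}
A \emph{system} is a measure preserving action of $F$ on a probability space $(X,dp)$, together with a function $f\ge0$ with $\n f_2=1$. It \emph{carries} a random word $w$ with parameters $(c,e)$ if there is a probability density $\Psi$ on $X\times\Omega$ such that:
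\begin{itemize}
\item under $\Psi$, both $p$ and $w(\omega)p$ have density $f^2$;
\item outside a set of $\Psi$-measure at most $e$,
\begin{equation}\label{eq:carry}
\Psi(p,\omega)\le2^cf(p)f(w(\omega)p)Q(\omega).
\end{equation}
\end{itemize}
For $c\ge1$, we say that $w$ has \emph{cost} $c$ if all the words $w(\omega)$ have length at most $cL$, and every system which carries $\nu$ with parameters $(1,0)$ carries $w$ with parameters $(c,c2^{-J^2})$.
\end{defn}

A cost is thus an upper bound. All costs below are at most $L$, so all words have length at most $L^2$. The cost does not involve $y$, although the words we construct will depend on $y$.

\begin{defn}
Let $y\in\mathcal Y$. A random word $w$ has, at $y$, the property
\begin{itemize}
\item $\NC(t)$, if $w(y)$ lies in any given ball of radius $2^{-t}$ with probability at most $2^{1-t/2}$;
\item $\Eq(t)$, if $\n{\E\pi_n(w(y))}\le n^{-4}$ for $2\le n\le2^t$;
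\item $\Jet(t)$, if its jet at $y$ lies in any given ball of radius $2^{-t}$ with probability at most $2^{-(30-\eps)t}$.
\end{itemize}
We say that a property \emph{holds at $y$ with cost $c$} if some random word of cost $c$ has it.
\end{defn}

If the walk driven by $\nu$ is too concentrated, then it is carried by a function on $G$ which is itself very concentrated. An equidistributed word of small cost cannot be carried by such a function. Together with the flattening lemma of Bourgain and Gamburd and the multiplicity argument of Sarnak and Xue (\cite{SX}), this gives the following.

\begin{thm}[See Section~\ref{sec:gap}]\label{thm:gap}
There is an absolute constant $c_0>0$ with the following property. If $\Eq(t)$ holds at $y$ with cost $t/4$ for every $t\in[t_1,L]$, then $\n{\E\pi_n(\nu(y))}\le1-c_0$ for $2^{L/4}\le n\le2^{L/2}$.
\end{thm}

\begin{thm}[See Section~\ref{sec:induction}]\label{thm:exist}
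For all $y\in\mathcal Y$ outside a set of volume $O(J^22^{-J^2})$, and for every $t\in[t_1,L]$, the properties $\Eq(t)$ and $\Jet(t)$ hold at $y$ with cost $O(\gamma t)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Countably many cubes $\mathcal Y$ parametrize almost all triples $(g_1,g_2,g_3)$. By the Borel--Cantelli lemma, for almost every $y\in\mathcal Y$ the conclusion of Theorem~\ref{thm:gap} holds for all large $J$. The intervals $[2^{L/4},2^{L/2}]$ cover all large $n$, and $J\ll\log\log n$ on them. The words of $\nu$ have length $O(J^{80000})$, so one of $g_1,\dots,g_5$ moves any given unit vector of $\pi_n$ by $\gg J^{-80000}$. Density handles the finitely many remaining $n$. Hence, with $A=160000$,
\begin{equation}\label{eq:dirichlet}
\sum_{i}\n{\pi_n(g_i)v-v}^2\gg_g(\log\log4n)^{-A}\n v^2\qquad(n\ge2).
\end{equation}
This bounds the largest eigenvalue of the averaging operator.

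Now let $v$ be a unit eigenvector with eigenvalue $-1+\lambda$, so that $\sum_i\n{\pi_n(g_i)v+v}^2=2k\lambda$. The traceless part $B$ of $vv^*$ lies in $\pi_3\oplus\pi_5\oplus\dots\oplus\pi_{2n-1}$. It has squared norm at least $1/2$, and $\sum_i\n{g_i\cdot B-B}^2\le8k\lambda$. So \eqref{eq:dirichlet} bounds $\lambda$ from below as well.
\end{proof}

Let us describe the proof of Theorem~\ref{thm:exist}. We regard words as functions on a small cube around $y$, and measure their entropy in the supremum norm on that cube. The product $a_1a_2$ of two independent copies of a word has twice the cost, but it need not have twice the entropy. We therefore insert a cheap \emph{marker} $U$, which equals $1$ on $N$ subvarieties of the cube but not at $y$. On these subvarieties, $a_1Ua_2$ equals $a_1a_2$. The restriction to them determines $a_1a_2$ on the whole cube, up to a small ambiguity. We then recover $a_1Ua_1^{-1}$, and with two markers we recover $a_1$ and $a_2$.

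The step is efficient because of the inequality $\log 6<3$. The cost of a marker grows like $N^{\log6}$. The entropy which the subvarieties can detect grows like the number of their triple intersections, which is of order $N^3$.

As the entropy grows we pass to smaller cubes. Here we use that $y$ is random: on most subcubes, most words differ from the others to a lower order of vanishing than they did before. Once this order is bounded, a restricted projection theorem of Gan, Guo and Wang (\cite{GGW}) takes us from the cube to the point $y$.

Several ingredients have well-known models. Gluing conditionally independent copies, as in Lemma~\ref{lem:cost}, is the method used for Sidorenko-type inequalities in \cite{Sz}. The markers are a variant of the nested commutators which solve picture-hanging puzzles (\cite{De}). The proof of Proposition~\ref{prop:restrict} is a pointwise form of the chain rule argument behind Han's inequality (\cite{Han}).

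\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

A random variable has \emph{density $\ll K$ at scale $r$} if it lies in each ball of radius $r$ with probability $\ll K$ times the volume of the ball. Equivalently, it has a density $\ll K$ after a uniform random perturbation of size $r$. \emph{Cells of size $r$} are the parts of a partition into sets of diameter at most $r$, each of which contains a ball of radius $\gg r$. We write $S^{(r)}$ for the $r$-neighborhood of $S$. The great circles of $G$ are the cosets of its maximal tori, and they are permuted by translations and by inversion.

The partial derivatives of order $j$ of $y\mapsto w(y)$ have norm at most $|w|^j$, where $|w|$ is the length of $w$. We have
\[
D(vw)=Dv+\Ad(v)Dw,\qquad D(vw^{-1})=Dv-\Ad(vw^{-1})Dw .
\]
For $q,v\in G$ we have $|qvq^{-1}-v|=2|\im q\times\im v|$. For vectors $\xi,\xi_1,\xi_2\in\R^3$ with $|\xi_1|,|\xi_2|\le1$ we have $|\xi||\xi_1\times\xi_2|\le|\xi\times\xi_1|+|\xi\times\xi_2|$. Hence, for $a,a',v_1,v_2\in G$,
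\begin{equation}\label{eq:cross}
|\im(a'^{-1}a)|\,|\im v_1\times\im v_2|\le\sum_{i=1}^2|av_ia^{-1}-a'v_ia'^{-1}| .
\end{equation}

\subsection{Operations on Random Words}

Let $\phi$ be a function on the sample space of a random word $w$. The \emph{reflection of $w$ along $\phi$} is $w(\omega)w(\omega')^{-1}$, where $\omega,\omega'$ have law $Q$, satisfy $\phi(\omega)=\phi(\omega')$, and are independent given this common value.

\begin{lem}\label{lem:cost}
The base word has cost $1$. Let $w,u$ be independent random words of costs $c,c'$.
\begin{enumerate}
\item The word $w^{-1}$ has cost $c$, and $uw$ has cost $c+c'$.
\item Every reflection $v$ of $w$ has cost $2c+J^2$.
\item For such $v$, independent of $u$, the word $uvu^{-1}$ is a reflection of $uw$. Its cost exceeds the bound in (2) by $2c'$.
\item If an event has probability at least $1-2^{-c-J^2}$, then $w$ conditioned on it has cost $c+1$.
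\end{enumerate}
\end{lem}

\begin{proof}
The bounds on lengths are clear. Fix a system which carries $\nu$ with parameters $(1,0)$, and let $\Psi,\Psi'$ be the densities of $w,u$.

For (1) use the densities $\Psi(w(\omega)^{-1}p,\omega)$ and $\Psi(p,\omega)\Psi'(w(\omega)p,\omega')/f(w(\omega)p)^2$. In the second case the bounds \eqref{eq:carry} multiply and the exceptional probabilities add.

For (2), let $\Psi(p,\phi)$ and $Q(\phi)$ denote the sums over the fiber of $\phi$ through $\omega$. Give $(p,\omega,\omega')$, where $\phi(\omega)=\phi(\omega')$, the density $\Psi(p,\omega)\Psi(p,\omega')/\Psi(p,\phi)$. Both $(p,\omega)$ and $(p,\omega')$ have law $\Psi$. So $w(\omega')p$ and its image $w(\omega)p$ under the reflection both have density $f^2$. The event $\Psi(p,\phi)<2^{-J^2}f(p)^2Q(\phi)$ has probability at most $2^{-J^2}$. Outside this event and the two exceptional sets, the density is at most
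\[
2^{2c+J^2}f(w(\omega')p)\,f(w(\omega)p)\,Q(\omega)Q(\omega')/Q(\phi).
\]
This is \eqref{eq:carry} for the reflection, with starting point $w(\omega')p$.

For (3), reflect $uw$ along the pair consisting of $\phi$ and the sample point of $u$.

For (4), keep the density $\Psi$. Since $\int f(p)f(wp)\,dp\le1$, the pairs which satisfy \eqref{eq:carry} and lie outside the event have $\Psi$-measure at most $2^c2^{-c-J^2}$. Add them to the exceptional set.
\end{proof}

\subsection{Estimates for Haar Measure}

\begin{lem}\label{lem:haar}
\begin{enumerate}
\item If $z$ has $\Eq(t)$ at $y$, then $z(y)$ has density $\ll1$ at scale $2^{-t}$.
\item For a Haar element $z$ and a real $3\times3$ matrix $B$, we have $|\E e^{i\tr(B\Ad z)}|\ll(1+\n B)^{-1/2}$.
\item If $|\im b_i|\ge\theta$ for $i\le4$, then the product of independent Haar conjugates of $b_1,\dots,b_4\in G$ has density $\ll\theta^{-3}$.
\end{enumerate}
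\end{lem}

\begin{proof}
Let $\chi_n$ be the character of $\pi_n$.

For (1), normalize the square of $\sum_{n\le2^{t-1}}n\chi_n$ to have integral $1$. This kernel is $\gg2^{3t}$ on a ball of radius $\gg2^{-t}$. Its convolution with the law of $z(y)$ is at most $\sum_nn^2n^{-4}\ll1$.

For (2), the function $\tr(B\Ad z)$ is a traceless quadratic form in $z\in\R^4$, which depends injectively on $B$. So two of its eigenvalues differ by $\gg\n B$. Let $r$ be the length of the projection of $z$ to the corresponding plane. Averaging over the rotations of this plane gives a Bessel function, which is $\ll(r^2\n B)^{-1/2}$. Finally, $r^2$ is uniform on $[0,1]$.

For (3), we have $|\chi_n(b_i)|\le1/\theta$. So the density is at most $\sum_nn^2\min(1,(n\theta)^{-4})\ll\theta^{-3}$.
\end{proof}

\begin{lem}\label{lem:base}
The base word has $\Eq(t)$ and $\Jet(t)$ at every $y\in\mathcal Y$, for $t_1\le t\le t_0$.
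\end{lem}

\begin{proof}
We have $\n{\E\pi_n(a_0(y))}\ll n2^{-10t_0}$, which gives $\Eq(t)$.

Now replace the $a_j$ by the Haar elements from which they came. This changes the jet of $u_0$ by $O(2^{-10t_0})$. The prefixes $h_j=a_0s_1\cdots s_{j-1}a_{j-1}$, for $1\le j\le57$, and the full product become independent Haar elements. The derivative with respect to $y_i$ is the sum of $19$ of the matrices $\Ad h_j$, multiplied by the derivative of the exponential map. The latter is uniformly invertible on $\mathcal Y$. By Lemma~\ref{lem:haar}(2), each of the three sums has an integrable characteristic function on $\R^9$. So the jet is bounded and has a bounded density. The same then holds for the inverse word.
\end{proof}

\subsection{Words on Small Cubes}

A dyadic cube $\Delta\subset\mathcal Y$ has \emph{generation} $R$ if its side is $2^{-R}$. Let $\Delta^*$ be the concentric closed cube with twice the side, and let $\n\phi_\Delta=\sup_{\Delta^*}|\phi|$. We always assume that $R\ge t_1$ and $1\le m\ll J^{800}$. In particular, factors of the form $(mL)^{O(m)}$ are $2^{o(R)}$.

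\begin{defn}
A random word is \emph{$(H,m)$-separated} on a cube $\Delta$ of generation $R$ if every set of sample points whose words have $\n\cdot_\Delta$-diameter at most $2^{-mR}$ has probability at most $2^{-H}$. We call $H$ the \emph{entropy} and $m$ the \emph{order}.
\end{defn}

This property is preserved when $H$ decreases or $m$ increases.

For $y_0\in\Delta^*$ we use the \emph{scaled variable} $\xi=2^R(y-y_0)$. Let $\phi$ be a word or a difference of two words, and let $d\ll J^{800}$. For bounded $\xi$, the Taylor polynomial $P$ of $\phi$ of degree $d$ satisfies
\begin{equation}\label{eq:taylor}
|\partial_\xi^\alpha(\phi-P)|\le2^{-(d+1/2)R}\qquad(|\alpha|\le d).
\end{equation}
For polynomials of degree at most $d$ in $\xi$, the largest coefficient and the supremum on $\Delta^*$ agree up to a factor $2^{O(d)}$. By Gelfond's inequality, these norms are multiplicative on real polynomials up to a factor $2^{O(d)}$.

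\begin{lem}\label{lem:poly}
Let $\Delta$ have generation $R$, and let $\phi$ be a difference of two words.
\begin{enumerate}
\item If $\n\phi_\Delta\le2^{-mR}$, then $|\partial_y^\alpha\phi|\le2^{-(m-1/2-|\alpha|)R}$ on $\Delta^*$ for $|\alpha|\le m$.
\item If $\Delta'\subset\Delta$ has generation $R'$ and $\n\phi_{\Delta'}\le2^{-(m+2)R'}$, then $\n\phi_\Delta\le2^{-mR}$.
\item Let $Z\subset\Delta^*$, and measure distances between words by the supremum on $Z$. The sample space of a random word has a partition into parts of diameter at most $2^{-mR}$, such that every set of diameter at most $2^{-mR}$ meets $2^{O(m^9)}$ parts.
\item Let $1/J\le\eta\le10^{-4}$, let $\eta m\ge1$, and put $m'=(1+200\eta)m$. If $\n\phi_\Delta\ge2^{-mR}/4$, then the $2^{-3R/2}$-neighborhood of $\{y\in\Delta^*:|\phi(y)|\le2^{-m'R}\}$ has volume at most $2^{-9R-39\eta R}$.
\end{enumerate}
\end{lem}

\begin{proof}
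Part (1) follows from \eqref{eq:taylor} with $d=\lceil m\rceil$ and the comparison of norms.

For (2), apply (1) at a point of $\Delta'$. The derivatives of order $|\alpha|\le\lceil m\rceil$ there are at most $2^{-(m+3/2-|\alpha|)R'}\le2^{-(m+3/2-|\alpha|)R}$. Now use \eqref{eq:taylor} on $\Delta$.

For (3), take the Voronoi partition of a maximal $2^{-mR}/2$-separated set. By \eqref{eq:taylor}, all words lie within $o(2^{-mR})$ of a vector space of dimension $O(m^9)$. The volume bound for separated sets in a normed space gives the claim.

For (4), take $d=\lceil m'\rceil\le2m$. Some real coordinate $P$ of the Taylor polynomial has supremum $\gg2^{-mR}$. If a polynomial of degree at most $d$ in one variable has logarithmic derivative exceeding $M$ in absolute value at a point, then that point is within $d/M$ of a root. Apply this along coordinate lines to all partial derivatives of $P$, with $M=2^{40\eta R}$. For bounded $\xi$ outside a set of volume $m^{O(1)}/M$, we get
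\[
|\partial^\alpha P(\xi)|\le M^{|\alpha|}|P(\xi)|\qquad\text{for all }\alpha .
\]
Expanding $P$ at such a point $\xi$ gives $|P(\xi)|\ge2^{-O(d)}2^{-mR-80\eta mR}$. It also gives $|P|\ge|P(\xi)|/2$ within distance $2^{-R/2}$ of $\xi$. So $\xi$ is not in the neighborhood under consideration.
\end{proof}

\subsection{Flattening and Restricted Projections}

For a measure $\sigma$ on $G$, let $\sigma_\delta$ be its convolution with the normalized indicator of the ball of radius $\delta$ around $1$.

\begin{thm}[{\cite{BG}; in this form \cite[Lemma 2.5]{BdS}}]\label{thm:flat}
Given $\alpha,\kappa>0$, there is $\epsilon>0$ such that the following holds for small $\delta$. Let $\sigma$ be a symmetric probability measure on $G$ with $\n{\sigma_\delta}_2^2\ge\delta^{-\alpha}$. Suppose that $\sigma*\sigma(S^{(r)})\le\delta^{-\epsilon}r^\kappa$ for every proper closed connected subgroup $S$ and every $r\ge\delta$. Then $\n{\sigma_\delta*\sigma_\delta}_2\le\delta^\epsilon\n{\sigma_\delta}_2$.
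\end{thm}

\begin{cor}\label{cor:flat}
There is an absolute constant $\epsilon_0>0$ such that the following holds for small $\delta$. Let $\sigma$ be a symmetric probability measure with $\sigma(C^{(r)})\le\delta^{-\epsilon_0}r^{1/36}$ for every great circle $C$ and every $r\ge\delta$. Then $\n{\pi_n(\sigma)}\le\delta^{\epsilon_0}$ for $\delta^{-1/4}\le n\le\delta^{-1/2}$.
\end{cor}

\begin{proof}
The hypothesis passes to convolution powers, and $\n{(\sigma*\sigma)_\delta}_2\ll\n{\sigma_\delta*\sigma_\delta}_2$. Applying Theorem~\ref{thm:flat} boundedly many times gives $\n{(\sigma^{*q})_\delta}_2^2\le\delta^{-1/8}$ for some $q\ll1$. The representation $\pi_n$ occurs $n$ times in $L^2(G)$, and the smoothing acts on it by a scalar which is at least $1/2$. Hence $n\n{\pi_n(\sigma)}^{2q}\le4\delta^{-1/8}$.
\end{proof}

\begin{thm}[{\cite[Theorem 2.1]{GGW}, for projections to lines}]\label{thm:ggw}
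Fix $M\ge2$, $0<\alpha<1$ and $\epsilon>0$. For each $\theta$ in a $\delta$-net of $[-1,1]$, tile $\R^M$ by $\delta\times1\times\dots\times1$ boxes whose short side is parallel to $(\theta^j/j!)_{0\le j<M}$. Let $\mathbb W$ be a set of such boxes. Let $\sigma$ be a non-zero finite measure on the unit ball, with $\sigma(B(x,r))\le C_\sigma r^\alpha$ for all $x$ and $r$. If every point in the support of $\sigma$ lies in $\gg\delta^{\epsilon-1}$ boxes of $\mathbb W$, then
\[
|\mathbb W|\gg_{M,\alpha,\epsilon}\sigma(\R^M)\,C_\sigma^{-1}\,\delta^{-1-\alpha+10^{10M}\sqrt\epsilon}.
\]
\end{thm}

\section{Equidistribution at Small Cost Implies a Gap}\label{sec:gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\sigma$ be the law of $\nu(y)$, and let $S$ be a maximal torus. We claim that for integers $\ell$ with $t_1\le2\ell\le L$, and with $r=4^{-\ell}$,
\begin{equation}\label{eq:return}
\sigma^{*\ell}(S^{(r)})\le2^{1-\ell}.
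\end{equation}
Suppose not. Let $F$ act on $G$ by $p\mapsto w(y)p$, and let $T\phi(p)=\E\phi(\nu(y)p)$. Take $\phi(p)=2^{-\dist(p,S)/r}$. For $q\in S^{(r)}$ we have $\phi(qp)\ge\phi(p)/2$, so $2^\ell T^\ell\phi\ge\phi$. Therefore $h=\sum_{0\le j<\ell}2^jT^j\phi$ satisfies $2Th\ge h$. Put
\[
I=\langle Th,h\rangle,\qquad f^2=h\cdot Th/I,\qquad\Psi(p,\omega)=Q(\omega)h(p)h(\nu(\omega)p)/I .
\]
Since $\nu$ is symmetric, both endpoints have density $f^2$ under $\Psi$. Since $h^2\le2If^2$, the system $(G,f)$ carries $\nu$ with parameters $(1,0)$.

Let $z$ have $\Eq(2\ell)$ at $y$ and cost $\ell/2$. Integrating \eqref{eq:carry} gives
\begin{equation}\label{eq:popular}
\tfrac12\le2^{\ell/2}\,\E\int f(p)f(z(y)p)\,dp .
\end{equation}
We bound the right-hand side. We have $f\le\sqrt{2/I}\,Th$ and $I\ge\n\phi_2^2/2\gg r^2$. The function $Th$ is a positive combination of left translates of $\phi$, of total weight at most $2^\ell$. Since $\dist(q,S)\le\dist(qp,S)+\dist(p,S)$,
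\[
\int\phi(p)\phi(qp)\,dp\le2^{-\dist(q,S)/(2r)}\int\sqrt{\phi(p)\phi(qp)}\,dp\ll r^22^{-\dist(q,S)/(2r)} .
\]
By Lemma~\ref{lem:haar}(1), if $q$ is any two-sided translate of $z(y)$, then $\E\,2^{-\dist(q,S)/(2r)}\ll r^2$. So the right-hand side of \eqref{eq:popular} is $\ll2^{\ell/2}4^\ell r^2=2^{-3\ell/2}$. This contradiction proves \eqref{eq:return}.

For a great circle $C=xS$ we have $\sigma^{*\ell}(C^{(r)})^2\le\sigma^{*2\ell}(S^{(2r)})$. A bound which is uniform over great circles passes to higher convolution powers. Hence $\sigma^{*L/4}(C^{(r)})\ll r^{1/4}$ for $2^{-L}\le r\le2^{-t_1}$. So $\sigma^{*L/4}$ satisfies the hypothesis of Corollary~\ref{cor:flat} with $\delta=2^{-L}$; for $r>2^{-t_1}$ that hypothesis is trivial. We conclude that $\n{\pi_n(\sigma)}\le2^{-4\epsilon_0}$ in the stated range.
\end{proof}

\section{From Non-Concentration to Equidistribution of Jets}\label{sec:upgrade}

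In this section $y$ is fixed, and all values, jets and properties are taken at $y$.

\subsection{Non-Concentration Implies Equidistribution}

\begin{lem}\label{lem:circle}
Let $\eps t\ge t_1$. Suppose that $\NC(t)$ holds with cost $3\gamma t$, and that $\Eq(\eps t)$ holds with cost $\gamma t$. Then there is a word of cost $O(\gamma t)$ which lies in the $2^{-3t}$-neighborhood of any given great circle with probability $\ll2^{-t/6}$.
\end{lem}

\begin{proof}
Put $\delta=2^{-t}$ and $\rho=2^{-\eps t/2}$. Let $u$ have $\NC(t)$. Let $v$ be the reflection, along a constant function, of a word with $\Eq(\eps t)$. Then $v$ has $\Eq(\eps t)$ too, and $uvu^{-1}$ has cost $O(\gamma t)$.

Partition $G$ into cells of size $\delta^{6/5}$. For fixed $v$, call $u$ \emph{heavy} if the cell of $uvu^{-1}$ has probability at least $\delta^{1/6}$. Two independent copies $v_1,v_2$ satisfy $|\im v_1\times\im v_2|\ge\rho$ outside an event of probability $O(\rho)$. In that case, by \eqref{eq:cross}, the cells of $uv_1u^{-1}$ and $uv_2u^{-1}$ confine $u$ to two balls of radius $\delta$. So $u$ is heavy for both with probability $\ll\delta^{-1/3}\delta^{1/2}$. By the Cauchy--Schwarz inequality, $u$ is heavy for $v$ with probability $\ll\rho^{1/2}$.

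By Lemma~\ref{lem:cost}(4), we may condition on the event that $u$ is not heavy and $|\re v|\ge\rho$. On a great circle the real part has the form $B\cos\theta$. The points where it is within $\delta^3$ of $\re v$ lie in two arcs of length $\ll(\delta^3/\rho)^{1/2}\le\delta^{6/5}$. So, for fixed $v$, the conjugates of $v$ in the $\delta^3$-neighborhood of the circle lie in $O(1)$ cells.
\end{proof}

\begin{prop}\label{prop:eq}
Let $t_0<t\le L$. Suppose that the hypotheses of Lemma~\ref{lem:circle} hold for every power of two in $[t/J,t]$, and that $\Eq(t/2)$ holds with cost $c$. Then $\Eq(t)$ holds with cost $c+O(\gamma t)$.
\end{prop}

\begin{proof}
Let $w$ be the independent product of the words given by Lemma~\ref{lem:circle} for these powers of two. It has cost $O(\gamma t)$. Let $\sigma$ be the law of the value of $ww'^{-1}$, where $w'$ is an independent copy.

Let $r=2^{-s}$ with $6t/J\le s\le2t$. Using the factor which corresponds to a power of two in $[s/6,s/3]$, we get $\sigma(C^{(r)})\ll r^{1/36}$ for every great circle $C$. So Corollary~\ref{cor:flat} applies with $\delta=2^{-2t}$, its hypothesis being trivial for larger $r$. Therefore the product of $\lceil2/\epsilon_0\rceil$ independent copies of $ww'^{-1}$ satisfies the required bound for $2^{t/2}\le n\le2^t$. Multiply it by an independent word with $\Eq(t/2)$.
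\end{proof}

\subsection{Equidistribution Implies the Jet Property}

\begin{lem}\label{lem:tune}
Let $t\ge t_1$, and suppose that $\Jet(t)$ holds with cost $c\le J^{-100}t$. Let $2^{-t}\le r_0,r_1\le1$. Then there is a reflection $x$ of cost $O(c+J^2)$ such that $|x(y)-1|\le r_0$ and $\n{Dx(y)}\ll r_1+L^2r_0$. Its jet has density $\ll2^{3\eps t}r_0^{-3}r_1^{-27}$ at scale $2^{-t}$.
\end{lem}

\begin{proof}
Let $w$ have $\Jet(t)$. Partition $G\times\R^{27}$ into products of cells of sizes $r_0$ and $r_1$. The jet of $w$ lies in a region of volume $L^{O(1)}$. So the parts of probability less than $2^{-\eps t}r_0^3r_1^{27}$ have total probability at most $L^{O(1)}2^{-\eps t}$. Condition on avoiding them, and let $x=ww'^{-1}$ be the reflection along the part containing the jet.

The bounds on the jet of $x$ follow from the formula for $D(ww'^{-1})$. Given $w'$, the jet of $w$ has density $\ll2^{2\eps t}r_0^{-3}r_1^{-27}$ at scale $2^{-t}$. The jet of $x$ is its image under an $L^{O(1)}$-bi-Lipschitz map.
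\end{proof}

\begin{prop}\label{prop:jet}
Let $t_0<t\le L$. Suppose that $\Eq(t)$ holds with cost $c$, and that $\Jet(\eps t/10)$ holds with cost $c'$, where $c+c'\le J^{-200}t$. Then $\Jet(t)$ holds with cost $O(c+c'+J^2)$.
\end{prop}

\begin{proof}
Put $s=\eps t/20$. Below, each $z_i$ is a new independent word with $\Eq(t)$. Every event which we remove has probability $\ll2^{-\eps s}$, so Lemma~\ref{lem:cost}(4) applies to it.

We first construct a word with a very small value and a non-degenerate derivative. Apply Lemma~\ref{lem:tune} to $\Jet(2s)$. With $(r_0,r_1)=(2^{-s},1)$ it gives a word $x_0$. With $(r_0,r_1)=(2^{-s},2^{-s})$ it gives independent words $b_1,\dots,b_4$. Form
\[
u=x_0\prod_{i=1}^4z_ib_iz_i^{-1}.
\]
Then $|u-1|\ll2^{-s}$ and $Du=Dx_0+O(L^22^{-s})$. The event $|\im b_i|<2^{-(1+3\eps)s}$ has probability at most $L^{O(1)}2^{-3\eps s}$, and we remove it for each $i$. By Lemma~\ref{lem:haar}(1) and (3), given $x_0$ and the $b_i$, the value of $u$ has density $\ll2^{3s+9\eps s}$ at scale $2^{-t}$.

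This value lies in one of $O(2^{3t-3s})$ cells of size $2^{-t}$. Remove the cells of probability less than $2^{3s-3t-\eps s}$, and let $x=uu'^{-1}$ be the reflection along the cell. Then
\[
|x-1|\le2^{-t},\qquad Dx=Dx_0-Dx_0'+O(L^22^{-s}).
\]
Given $u'$, the law of $x_0$ is $\ll2^{10\eps s}$ times its original law. So $Dx$ is bounded and has density $\ll2^{16\eps s}$ at scale $L^22^{-s}$. Consequently, outside an event of probability $2^{-s/3}$, the derivatives of three independent copies of $x$ form a map $\R^9\to\g^3$ whose least singular value is at least $2^{-s/2}$.

Now take independent copies $x_1,\dots,x_{165}$, and form
\[
w=z_0\prod_{j=1}^{165}z_jx_jz_j^{-1}.
\]
Condition on the above bound for each of the $55$ consecutive triples. Up to an error $O(L^22^{-t})$, the jet of $w$ is
\[
\Big(z_0,\ Dz_0+\Ad(z_0)\sum_j\Ad(z_j)Dx_j\Big).
\]
Fix $z_0$ and the $x_j$. By Lemma~\ref{lem:haar}(1), for an upper bound at this scale we may treat $z_1,\dots,z_{165}$ as Haar elements. For $\chi\in\Hom(\R^9,\g)$, every triple contains an index with $\n{Dx_j\,\chi^{\mathsf T}}\gg2^{-s/2}\n\chi$. By Lemma~\ref{lem:haar}(2), the characteristic function of the sum is $\ll(1+2^{-s/2}\n\chi)^{-55/2}$. So the sum has density $\ll2^{27s/2}$. Averaging over $z_0$, we find that a ball of radius $2^{-t}$ has probability at most $L^{O(1)}2^{27s/2-30t}\le2^{-(30-\eps)t}$.
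\end{proof}

\section{Doubling the Entropy}\label{sec:double}

In this section $\Delta$ is a cube of generation $R$, and $y\in\Delta$. We fix $\eta\in[1/J,10^{-4}]$ and a power of two $N$ with $16\le N\le\eta m/20$. We assume that $\Eq(2R)$ and $\Jet(2R)$ hold at $y$ with cost $c_*$, where $J^2\le c_*\le J^{-1000}N^{-3}R$. Our goal is the following.

\begin{prop}\label{prop:double}
Suppose that a word $a$ of cost $c\le J^{-1000}R$ is $(H,m)$-separated on $\Delta$, where $4H\le N^3\eta R$. Then some word of cost $2c+O(N^{2.59}c_*)$ is $(2H-3R,(1+500\eta)m)$-separated on $\Delta$.
\end{prop}

\subsection{Words Which Vanish Inside the Cube}

Let $x$ be the reflection given by Lemma~\ref{lem:tune} with $t=2R$, $r_0=2^{-(1+2\eta)R}$ and $r_1=1$. Its \emph{zero set} is $Z(x)=\{y'\in\Delta^*:x(y')=1\}$.

\begin{lem}\label{lem:triple}
Let $x_1,x_2,x_3$ be independent copies of $x$. On an event of probability at least $1-2^{-\eta R/2}$ one can define a point $p\in Z(x_1)\cap Z(x_2)\cap Z(x_3)$, such that for every $E\subset\Delta^*$,
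\[
\Pr(p\text{ is defined and }p\in E)\le2^{9R+19\eta R}\vol\big(E^{(2^{-3R/2})}\big).
\]
\end{lem}

\begin{proof}
Let $b=(\im x_i(y))_i\in\R^9$, and let $M=(Dx_i(y))_i$, a $9\times9$ matrix. We have $|b|\ll r_0$ and $\n M\ll1$. A perturbation $(b',M')$ of size $O(2^{-2R})$ has density $\ll2^{18\eps R}r_0^{-9}$. So the least singular value of $M$ is at least $2^{-\eta R}$, outside an event of probability $\ll2^{18\eps R-\eta R}$.

Assume this bound. The map $h\mapsto(\im x_i(y+h))_i$ takes the value $b$ at $0$. Its differential is $M+O(L^42^{-R})$ for $|h|\le2^{-R}$. By the contraction mapping theorem, it has a zero
\[
h=-M^{-1}b+O(L^42^{\eta R-2R}),\qquad|h|\ll2^{-R-\eta R}.
\]
Put $p=y+h\in\Delta^*$. Each $x_i(p)$ is real and close to $1$, so it equals $1$.

If $p\in E$, then $y-M'^{-1}b'\in E^{(2^{-3R/2})}$. For given $M'$, this confines $b'$ to a set of volume $\ll\vol(E^{(2^{-3R/2})})$. Now use the density bound, with $r_0^{-9}=2^{9R+18\eta R}$.
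\end{proof}

\begin{lem}[Markers]\label{lem:marker}
There is a reflection $U$ of cost $O(6^{\log N}c_*)$, whose sample point determines $N$ independent copies $x_1,\dots,x_N$ of $x$, called its labels, with the following properties.
\begin{enumerate}
\item $U=1$ on $Z(x_1)\cup\dots\cup Z(x_N)$.
\item $U=zU^\circ z^{-1}$, where $z$ has $\Eq(2R)$ at $y$ and is independent of $U^\circ$ and the labels.
\item $|U(y)-1|\le Nr_0$, and $|\im U(y)|\ge2^{-(5N-3)R}$ outside an event of probability $O(N2^{-R})$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction over all powers of two. For one label take $zxz^{-1}$. The density bound in Lemma~\ref{lem:tune} gives $\Pr(|\im x(y)|<2^{-2R})\le2^{-R}$.

Suppose that $u,v$ are independent markers with $N$ labels each, and of cost $c_N$. By Lemma~\ref{lem:cost}(3), the word $uvu^{-1}$ has cost $3c_N$. Reflect it along the labels of $u$ together with the whole sample point of $v$. The result is
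\[
U^\circ=uvu^{-1}\cdot u'v^{-1}u'^{-1},
\]
where $u,u'$ have the same labels and are independent given these. Let $U=zU^\circ z^{-1}$ with a new $z$, and give it the labels of $u$ and of $v$. Its cost is $6c_N+O(c_*)$. On the zero set of a label of $v$ we have $v=1$, and on that of a label of $u$ we have $u=u'=1$. In both cases $U=1$.

Now evaluate at $y$, and put $q=u'^{-1}u$. Then
\[
|U-1|=2|\im q\times\im v|\le2|v-1| .
\]
Use the randomness of the outer conjugator of $u$, and then that of $v$. By Lemma~\ref{lem:haar}(1), outside an event of probability $O(2^{-R})$ we have
\[
|u-u'|\ge2^{-R}|\im u|,\qquad|\im q\times\im v|\ge2^{-R}|\im q||\im v| .
\]
Since $q$ and $U$ are close to $1$, it follows that $|\im U|\ge2^{-3R}|\im u||\im v|$. This gives (3) for $2N$ labels.
\end{proof}

\subsection{Restriction to the Zero Sets}

The next proposition says that a random word of moderate entropy is almost determined by its restriction to $N$ zero sets.

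\begin{prop}\label{prop:restrict}
Let $w\colon(\Omega,Q)\to F$ be a random word, and let $x_1,\dots,x_N$ be copies of $x$, independent of each other and of $w$. Put $m'=(1+200\eta)m$. There is an event $\mathcal G$ in the variables $(\omega,x_1,\dots,x_N)$, of probability at least $1-2^{-\eta R/3}$, with the following property.

Fix $x_1,\dots,x_N$. Let $E\subset\Omega$ be a set on which $\mathcal G$ holds, and whose words differ by at most $2^{-m'R}$ on $\bigcup_iZ(x_i)$. Then $E$ is the union of a set of mass at most $2^{-N^3\eta R/2}$ and at most $2^R$ sets of $\n\cdot_\Delta$-diameter at most $2^{-mR}$.
\end{prop}

\begin{proof}
Put $\tau=\eta R$, so that $N^3$ and $Nm^9$ are $o(\tau)$. Order the three-element subsets $S$ of $\{1,\dots,N\}$, and let $p_S$ be the point given by Lemma~\ref{lem:triple}. We use three partitions of $\Omega$.
\begin{itemize}
\item $\mathcal A_S$ is the join, over $i\notin S$, of the partitions of Lemma~\ref{lem:poly}(3) for $Z(x_i)$ and order $m'$.
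\item $\mathcal C_S$ records the cell of size $2^{-m'R}$ which contains $w(\omega)(p_S)$. It is trivial if $p_S$ is undefined.
\item $\mathcal B_S$ is the join of the $\mathcal C_{S'}$ for $S'<S$.
\end{itemize}
We write $\mathcal A(\omega)$ for the part of a partition $\mathcal A$ which contains $\omega$. We write $Q(\mathcal C\mid\mathcal A)$ for the function $\omega\mapsto Q(\mathcal C(\omega)\mid\mathcal A(\omega))$.

Call $\omega'$ \emph{near} $\omega$ if $\n{w(\omega')-w(\omega)}_\Delta\le2^{-mR}/4$, and \emph{far} from $\omega$ otherwise. Let $\mathcal G$ be the event that all $p_S$ are defined and that the following hold for all $S$.
\begin{enumerate}
\item The points of $\mathcal A_S(\omega)\cap\mathcal C_S(\omega)$ far from $\omega$ have mass at most $2^{-9\tau}Q(\mathcal A_S(\omega))$.
\item $Q(\mathcal B_S\mid\mathcal A_S)\ge2^{-2\tau}$.
\item $Q(\mathcal C_S\mid\mathcal B_S)\le2^\tau Q(\mathcal C_S\mid\mathcal A_S\vee\mathcal B_S)$.
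\end{enumerate}
We claim that, on the event that all $p_S$ are defined, each condition fails with probability at most $2^{-\tau}$.

For (1), fix $\omega$ and the $x_i$ with $i\notin S$. This fixes $\mathcal A_S(\omega)$ and does not change the law of $p_S$. By Lemmas~\ref{lem:poly}(4) and~\ref{lem:triple}, a given far point lies in $\mathcal C_S(\omega)$, with $p_S$ defined, with probability at most $2^{-20\tau}$. Now apply Markov's inequality.

For (2), every $S'\ne S$ contains an index $i\notin S$, and $p_{S'}\in Z(x_i)$. So a part of $\mathcal A_S$ meets at most $2^{O(N^3)}\le2^\tau$ parts of $\mathcal B_S$. The intersections of relative mass less than $2^{-2\tau}$ have total relative mass at most $2^{-\tau}$.

For (3), the ratio $Q(\mathcal C_S\mid\mathcal B_S)/Q(\mathcal C_S\mid\mathcal A_S\vee\mathcal B_S)$ has mean at most $1$ on each part of $\mathcal A_S\vee\mathcal B_S$.

This proves the claim, and hence the bound on the probability of $\mathcal G$.

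Now fix the $x_i$ and the set $E$. Call $\omega$ \emph{settled by $S$} if the points of $\mathcal A_S(\omega)$ near $\omega$ have mass at least $2^{-9\tau}Q(\mathcal A_S(\omega))$. A part of $\mathcal A_S$ contains at most $2^{9\tau}$ settled points at mutual distances greater than $2^{-mR}/2$. So its settled points are covered by $2^{9\tau}$ sets of diameter at most $2^{-mR}$. The set $E$ meets at most $2^{O(Nm^9)}\le2^\tau$ parts of $\mathcal A_S$. Therefore the points of $E$ which are settled by some $S$ are covered by $N^32^{10\tau}\le2^R$ such sets.

Let $\omega\in E$ be settled by no $S$. Condition (1) gives $Q(\mathcal C_S\mid\mathcal A_S)\le2^{1-9\tau}$. Then (2) and (3) give $Q(\mathcal C_S\mid\mathcal B_S)\le2^{-5\tau}$. Multiplying over $S$, we see that the part of $\bigvee_S\mathcal C_S$ containing $\omega$ has mass at most $2^{-5\tau\binom N3}$. The set $E$ meets at most $2^\tau$ of these parts. Finally, $5\binom N3-1\ge N^3/2$.
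\end{proof}

\subsection{Completing the Proof of Proposition~\ref{prop:double}}

Take independent copies $a_1,a_2$ of $a$ and independent markers $U_1,U_2$. Put
\[
W_0=a_1a_2,\qquad W_1=a_1U_1a_2,\qquad W_2=a_1U_2U_1a_2 .
\]
Since $\log6<2.59$, the word $W_2$ has cost $2c+O(N^{2.59}c_*)$. Let
\[
m_0=(1+\eta)m,\qquad m_1=(1+200\eta)m_0,\qquad m_2=(1+200\eta)m_1 .
\]
Then $m_0\ge m+20N$ and $m_2\le(1+500\eta)m$. Consider the following three events.
\begin{itemize}
\item The event $\mathcal G$ for the word $W_0$, the order $m_0$ and the labels of $U_1$.
\item The event $\mathcal G$ for the word $W_1$ with $U_1$ fixed, the order $m_1$ and the labels of $U_2$.
\item The event $|\im U_1(y)\times\im U_2(y)|\ge2^{-11NR}$.
\end{itemize}
By Proposition~\ref{prop:restrict} and Lemma~\ref{lem:marker}(2),(3), their intersection has probability at least $1-2^{-\eta R/4}$. By Lemma~\ref{lem:cost}(4), we may condition $W_2$ on it.

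Fix the sample points of $U_1,U_2$. Let $E$ be a set of pairs $(a_1,a_2)$ for which the three events hold, and on which $W_2$ has diameter at most $2^{-m_2R}$. It suffices to show that $E$ has unconditioned probability $\ll2^{2R-2H}$.

On the zero sets of the labels of $U_2$ we have $W_2=W_1$. So, apart from a set of mass $2^{-2H}$, the set $E$ is a union of $2^R$ sets on which $W_1$ has diameter at most $2^{-m_1R}$. On the zero sets of the labels of $U_1$ we have $W_1=W_0$. So each of these sets is, apart from a set of mass $2^{-2H}$, a union of $2^R$ sets on which $W_0$ has diameter at most $2^{-m_0R}$. It remains to show that each of the resulting sets $E'$ has mass $\ll2^{-2H}$.

On $E'$ the words $a_1U_ia_1^{-1}=W_iW_{i-1}^{-1}$, for $i=1,2$, have diameter $\ll2^{-m_0R}$. Let $(a_1,a_2),(a_1',a_2')\in E'$. By \eqref{eq:cross},
\[
|\im(a_1'^{-1}a_1)|\,|\im U_1\times\im U_2|\ll2^{-m_0R}\qquad\text{on }\Delta^* .
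\]
The second factor has supremum at least $2^{-11NR}$. Replace the words by their Taylor polynomials of degree $\lceil m_0\rceil$, and apply Gelfond's inequality to the coordinates of the two factors. This gives
\[
\n{\im(a_1'^{-1}a_1)}_\Delta\le2^{-(m_0-11N-1)R}\le2^{-(m+1)R}.
\]
As $\Delta^*$ is connected, $\n{a_1\mp a_1'}_\Delta\ll2^{-(m+1)R}$ for one choice of sign. The same follows for $a_2=a_1^{-1}W_0$. So on $E'$ each of $a_1,a_2$ ranges over two sets of diameter at most $2^{-mR}$. Hence $E'$ has mass at most $4\cdot2^{-2H}$. \qed

\section{Passing to Smaller Cubes}\label{sec:order}

The two propositions of this section are the only places where points $y$ are discarded.

\subsection{Lowering the Order}

\begin{lem}\label{lem:simplex}
Let $m\ge1000$, and let $\Delta$ have generation $R$. Take ten subcubes of generation $128R$ whose centers span a simplex of volume at least $2^{-R/m}$ in the scaled variable. If a difference of words $\phi$ has norm at most $2^{-0.95m\cdot128R}$ on each subcube, then $\n\phi_\Delta\le2^{-(m+2)R}$.
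\end{lem}

\begin{proof}
Let $P$ be the Taylor polynomial of $\phi$ on $\Delta$ of degree $d=\lceil m\rceil+5$. By Lemma~\ref{lem:poly}(1), the derivatives of $\phi$ of order at most $0.9d$ are at most $2^{-5mR}$ at the ten centers. By \eqref{eq:taylor}, the scaled derivatives of $P$ of these orders are $\ll2^{-(m+5)R}$ there.

Write $P$ as a homogeneous polynomial of degree $d$ in the ten barycentric coordinates. In each monomial, some coordinate has exponent at least $d/10$. The other nine coordinates form an affine chart centered at the corresponding vertex. In this chart, the coefficient of the monomial is a Taylor coefficient of order at most $0.9d$. So every coefficient is at most $m^{O(m)}2^{-(m+5)R}$. The barycentric coordinates are $\ll2^{R/m}$ on $\Delta^*$. Therefore $\n P_\Delta\le m^{O(m)}2^{-(m+3)R}$.
\end{proof}

\begin{prop}\label{prop:order}
Let $m\ge1000$, let $J^{-2}\le\beta\le1/2$, and put $q=\lceil11\ln(1/\beta)\rceil$. Suppose that a word of cost $c\le J^{-1000}R$ is $(H,m)$-separated on a cube $\Delta$ of generation $R\le\beta H$. Then, for all but a proportion $2^{-J^2}$ of the subcubes $\Delta'$ of generation $2^{7q}R$, some word of cost $c+1$ is $((1-2\beta)H,0.96m)$-separated on $\Delta'$.
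\end{prop}

\begin{proof}
Choose nested cubes $\Delta=\Delta_0\supset\dots\supset\Delta_q$ of generations $R_i=128^iR$ uniformly at random, independently of $\omega$. Let $\mathcal P_i$ be the join, over $1\le j\le i$, of the partitions of Lemma~\ref{lem:poly}(3) for the cube $\Delta_j$, the set $Z=\Delta_j^*$ and the order $0.95m$. The \emph{excess} of a part $E$ is $H+\log Q(E)$. The only part of $\mathcal P_0$ has excess $H$.

Fix $\Delta_i$, and a part $E$ of $\mathcal P_i$ with excess $11\kappa>\beta H$. Call $\omega\in E$ \emph{heavy} for $\Delta_{i+1}$ if $Q(\mathcal P_{i+1}(\omega))\ge2^{-\kappa}Q(E)$. For each $\Delta_{i+1}$, the heavy points fill at most $2^\kappa$ parts.

Take ten independent choices of $\Delta_{i+1}$. They satisfy the volume condition of Lemma~\ref{lem:simplex} outside an event of probability $\ll2^{-R/(9m)}$, as one sees from the distance of each center to the affine span of the previous ones. When the condition holds, intersect ten parts, one for each choice. By Lemmas~\ref{lem:simplex} and~\ref{lem:poly}(2), the intersection has $\n\cdot_\Delta$-diameter at most $2^{-mR}$, and so has mass at most $2^{-H}$. Hence the points which are heavy for all ten choices have mass at most $2^{10\kappa-H}=2^{-\kappa}Q(E)$. Since $\kappa\ge R/11$, H\"older's inequality gives
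\[
\Pr(\omega\text{ is heavy for }\Delta_{i+1}\mid\omega\in E)\ll2^{-R/(90m)}.
\]
If $\omega$ is not heavy, the excess of its part is multiplied by at most $10/11$. As $(10/11)^q\le\beta$, we get $Q(\mathcal P_q(\omega))\le2^{-(1-\beta)H}$ outside an event of probability $2^{-R/(100m)}$.

By Markov's inequality, for all but a proportion $2^{-R/(200m)}\le2^{-J^2}$ of the cubes $\Delta_q$, this bound fails on a set of $\omega$ of mass at most $2^{-R/(200m)}$. We remove that set, using Lemma~\ref{lem:cost}(4).

Finally, consider a set of $\n\cdot_{\Delta_q}$-diameter at most $2^{-0.96mR_q}$. By Lemma~\ref{lem:poly}(2), it has $\n\cdot_{\Delta_j}$-diameter at most $2^{-0.95mR_j}$ for every $j$. So it meets at most $2^{O(qm^9)}\le2^{\beta H-1}$ parts of $\mathcal P_q$.
\end{proof}

\subsection{From a Cube to a Point}

\begin{prop}\label{prop:point}
Fix an integer $K$ and a number $m\le K/1000$, both independent of $J$. Let $\Delta$ have generation $R$, and put $t=KR/2$. Suppose that a word $w$ of cost $2\gamma t$ is $(t,m)$-separated on $\Delta$. Then $\NC(t)$ holds with cost $3\gamma t$ at every $y\in\Delta$ outside a set of relative volume $2^{-J^2}$.
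\end{prop}

\begin{proof}
In this proof constants may depend on $K$. Put $\delta=2^{-t}$. Call $(y,\omega)$ \emph{heavy} if the ball of radius $2\delta$ around $w(\omega)(y)$ has probability at least $\delta^{1/2}$ for the law of $w(y)$. We show that the heavy pairs in $\Delta\times\Omega$ have relative measure $\ll\delta^\epsilon$, for some $\epsilon=\epsilon(K)>0$. The proposition then follows from Markov's inequality, after removing the heavy $\omega$ by Lemma~\ref{lem:cost}(4).

Let $P_{\omega,0},\dots,P_{\omega,3}$ be the coordinates of the Taylor polynomial of $w(\omega)$ of degree $K$, in the scaled variable. The error is at most $\delta$. Put $B=K+1$. For $\xi_0\in[-2,2]^9$, define
\[
\xi(\theta)=\xi_0+(\theta,\theta^B,\dots,\theta^{B^8}),\qquad\Phi_\omega(\theta)=\sum_{i=0}^3\theta^{iB^9}P_{\omega,i}(\xi(\theta)).
\]
The polynomial $\Phi_\omega$ has degree less than $M=4B^9$. It determines the $P_{\omega,i}$ through a linear map of bounded norm. Let $\sigma$ be the law of its coefficient vector in the basis $\theta^j/j!$, scaled by a constant to lie in the ball of radius $1/2$, and then smoothed at scale $\delta$.

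Since $2^{-mR}\ge\delta^{1/500}$, separation shows that balls of radius $\delta^{1/100}$ have $\sigma$-measure $\ll\delta$. It follows that $\sigma(B(x,r))\ll\delta^{-1/100}r^{9/10}$ for all $x$ and $r$.

Let $\theta$ belong to a $\delta$-net of $[-1,1]$. Suppose that $(\xi(\theta'),\omega)$ is heavy for some $\theta'$ within $2\delta$ of $\theta$. Then an interval of length $O(\delta)$ around $\Phi_\omega(\theta)$ has probability at least $\delta^{1/2}$. So the $\delta$-neighborhoods of the coefficient vectors of all such $\omega$ are covered by $O(\delta^{-1/2})$ of the boxes in Theorem~\ref{thm:ggw}. Let $\mathbb W$ consist of these boxes, for all $\theta$ in the net. Then $|\mathbb W|\ll\delta^{-3/2}$.

Choose $\epsilon$ with $10^{10M}\sqrt\epsilon\le1/10$. Apply Theorem~\ref{thm:ggw}, with $\alpha=9/10$, to the restriction of $\sigma$ to the points which lie in at least $\delta^{\epsilon-1}$ boxes. This restriction has mass $\ll\delta^{-3/2-1/100+18/10}\le\delta^{1/4}$. So the pairs $(\theta,\omega)$ for which $(\xi(\theta),\omega)$ is heavy have measure $\ll\delta^\epsilon$. Integrating over $\xi_0$ finishes the proof.
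\end{proof}

\section{The Induction on Scales}\label{sec:induction}

We now prove Theorem~\ref{thm:exist}. Let $C_1\ge1$ be at least twice the implied constant in Proposition~\ref{prop:eq}. Let $C_2\ge C_1$ be at least $3C_1$ times the implied constant in Proposition~\ref{prop:jet}. Finally, let $j_0$ be an integer which is large in terms of $C_2$ and independent of $J$.

\subsection{The Stages}

For $j\ge j_0$ put
\[
\eta_j=j^{-1},\qquad\beta_j=j^{-2},\qquad s_j=7\lceil22\ln j\rceil ,
\]
so that $2^{s_j}\le j^{110}$. Let $N_j$ and $K_j$ be the least powers of two which are at least $j^{300}$ and $j^{780}$, respectively.

Let $u\in[t_0/J,L]$ be a power of two. Define
\[
R_{j_0}=2u/K_{j_0},\qquad R_j=2^{-s_j}R_{j-1},\qquad H_j=K_jR_j ,
\]
and let $j_1$ be the largest index with $R_{j_1}\ge t_1$. Then $j_1\le J$ and $H_{j_1}\le t_0$. Moreover $j_1\to\infty$ as $J\to\infty$, uniformly in $u$. For $j_0\le j\le j_1$ put
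\[
m_j=\max\big(j^{303},\ 0.97^{\,j_1-j}K_{j_1}\big),\qquad e_j=\sum_{j<i\le j_1}(s_i+2)i^{-2}\le\tfrac12 .
\]
We have $m_j\le2J^{780}$ and $m_{j-1}\ge0.97m_j$. For large $J$ we also have $m_{j_0}=j_0^{303}$.

Call a cube of generation $R_j$ \emph{$j$-good} if some word of cost $(\frac12+e_j)\gamma H_j$ is $((1-e_j)H_j,m_j)$-separated on it. For $j>j_0$, put $e_j'=e_j+s_jj^{-2}$. Call a cube of generation $R_j$ \emph{$j$-ready} if some word of cost $(\frac12+e_j')\gamma H_{j-1}$ is $((1-e_j')H_{j-1},1.01m_j)$-separated on it. All these costs are at most $\gamma H_{j-1}\le2\gamma j^{890}R_j\le J^{-1000}R_j$.

For each $j$-ready cube, apply Proposition~\ref{prop:order} with $\beta=\beta_j$. Since $0.96\cdot1.01<0.97$, all but a proportion $2^{-J^2}$ of its subcubes of generation $R_{j-1}$ are $(j-1)$-good. Discard the other subcubes. For each $j_0$-good cube, apply Proposition~\ref{prop:point} with $K=K_{j_0}$, $m=m_{j_0}$ and $t=u$, and discard its exceptional set.

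There are at most $J$ values of $u$, and at most $J$ values of $j$ for each. So the discarded set has volume $O(J^22^{-J^2})$. From now on, $y$ is a point which was not discarded.

\begin{lem}\label{lem:chain}
Let $u\in[t_0/J,L]$ be a power of two. Suppose that $\Eq(t)$ and $\Jet(t)$ hold at $y$ with cost $C_2\gamma t$ for all $t\in[t_1,u/2]$. Then $\NC(u)$ holds at $y$ with cost $3\gamma u$.
\end{lem}

\begin{proof}
We show by downward induction on $j$ that the cube of generation $R_j$ containing $y$ is $j$-good. The case $j=j_0$ proves the lemma, since $y$ was not discarded.

For $j=j_1$ we have $m_jR_j=H_j\le t_0$. By Lemmas~\ref{lem:base} and~\ref{lem:haar}(1), the base word is $(H_j,m_j)$-separated. It has cost $1$.

Suppose that the cube of generation $R=R_j$ is $j$-good, where $j>j_0$. We have $H_{j-1}=2^sH_j$ for an integer $s$ with $1\le s\le s_j$. We apply Proposition~\ref{prop:double} $s$ times on this cube, with $\eta=\eta_j$, $N=N_j$ and $c_*=2C_2\gamma R$.

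Let us check the hypotheses. We have $t_1\le2R\le u/2$, so the required words exist, and $J^2\le c_*\le J^{-1000}N^{-3}R$. The order stays between $m_j$ and $(1+500/j)^{s_j}m_j\le1.01m_j$. Hence $N\le2j^{300}\le\eta m/20$. The entropy stays below $H_{j-1}\le2j^{890}R$, while $N^3\eta R\ge j^{899}R$.

Each application doubles the entropy, up to a loss of $3R\le j^{-2}H_j$. It doubles the cost, up to an additional
\[
O(N^{2.59}c_*)=O(C_2\gamma j^{777}R)\le j^{-2}\gamma H_j ,
\]
by the choice of $j_0$. So the costs stay below $\gamma H_{j-1}$, and after $s$ applications we find that the cube is $j$-ready. Since $y$ was not discarded, its cube of generation $R_{j-1}$ is $(j-1)$-good.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:exist}}

We show, by induction on $\lceil\log t\rceil$, that for $t\in[t_1,L]$ the property $\Eq(t)$ holds at $y$ with cost $C_1\gamma t$, and $\Jet(t)$ holds at $y$ with cost $C_2\gamma t$. For $t\le t_0$ this is Lemma~\ref{lem:base}, because $\gamma t\ge1$.

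Let $t>t_0$, and let $u\in[t/J,t]$ be a power of two. By the induction hypothesis and Lemma~\ref{lem:chain}, $\NC(u)$ holds with cost $3\gamma u$. Also $t_1\le\eps u\le t/2$, so $\Eq(\eps u)$ holds with cost $C_1\gamma\eps u\le\gamma u$. Proposition~\ref{prop:eq} now gives $\Eq(t)$ with cost
\[
C_1\gamma t/2+O(\gamma t)\le C_1\gamma t .
\]
Finally, $\Jet(\eps t/10)$ holds with cost $C_2\gamma\eps t/10\le\gamma t$, and $J^2\le\gamma t$. So Proposition~\ref{prop:jet} gives $\Jet(t)$ with cost $C_2\gamma t$. \qed

\section*{Index}

\begin{itemize}
\item $G$, $\g$, $\pi_n$ -- the unit quaternions, their Lie algebra, and the irreducible representation of dimension $n$.
\item $\mathcal Y$ -- a cube of parameters for $(g_1,g_2,g_3)$.
\item $w(y)$, $Dw(y)$ -- the value and the derivative of a word, which together form its jet.
\item $J$, $L=2^J$ -- the representations under study have $\log n\asymp L$.
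\item $\eps,\gamma,t_1,t_0$ -- the powers of $J$ fixed in Section~\ref{sec:ideas}.
\item $\nu$ -- the base word, relative to which the cost is defined (Definition~\ref{def:cost}).
\item $\NC(t),\Eq(t),\Jet(t)$ -- the three properties of a random word at scale $2^{-t}$.
\item $\Delta$, $R$, $\n\cdot_\Delta$ -- a dyadic cube, its generation, and the supremum norm on its double.
\item $H$, $m$ -- the entropy and the order of a separated word.
\item $Z(x)$, $U$, $N$ -- a zero set, a marker, and the number of its labels.
\end{itemize}

\end{document}
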